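\documentclass[11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\eps{\epsilon}
\def\cW{{\mathcal W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The spectral gap of nearly extremal Reissner--Nordstr\"om--de Sitter black holes and the failure of linear strong cosmic censorship}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger operators that govern scalar and gravito--electromagnetic waves on a Reissner--Nordstr\"om--de Sitter black hole, in the limit where the surface gravity $\kappa$ of the event horizon tends to zero. For any fixed $B$ we determine all resonances in the half--plane $\Im\omega\geq -B\kappa$, with no restriction on $\Re\omega$ or on the angular momentum. This yields the asymptotics of the spectral gap. As an application we show that, on an open set of black holes, every solution of the wave or Klein--Gordon equation with smooth data extends across the Cauchy horizon with locally finite energy. No symmetry is imposed on the data. This proves the violation of linear strong cosmic censorship that was found numerically by Cardoso, Costa, Destounis, Hintz and Jansen.
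\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the family of equations
\begin{equation}\label{eq:S}
-u''(x)+V(x)u(x)=\omega^2u(x),\qquad x\in\R,
\end{equation}
which appears when a linear field on a Reissner--Nordstr\"om--de Sitter black hole is decomposed into spherical harmonics. For large angular momentum $\ell$ the potential is a barrier of height about $\ell^2$ with two exponential tails. The left tail behaves like $e^{2\kappa x}$, where $\kappa$ is the surface gravity of the event horizon, and $\kappa\to0$ as the black hole becomes extremal. We want to find the resonances closest to the real axis. To do so we have to control the limits $\kappa\to 0$, $\ell\to\infty$ and $\omega\to0$ or $\infty$ \emph{at arbitrary relative speeds}.

Our starting point is the work of Costin, Donninger, Schlag and Tanveer \cite{CDST} on semiclassical scattering by exponential tails at real energies; see \cite{CSST} for inverse square tails. In \cite{CDST} the tail is never treated as a perturbation. A Liouville--Green transform turns it into a modified Bessel equation whose order $\nu$ is the frequency measured in units of the decay rate. Uniformity in both parameters is then obtained by treating bounded and large $\nu$ separately. We carry this scheme over to complex frequencies and to a decay rate which itself degenerates.

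For bounded $\nu$ the normal form is again Bessel's equation, or Legendre's if $\ell$ stays bounded. For large $\nu$, the authors of \cite{CDST} match Airy functions at the turning point. We only need to show that a Wronskian does not vanish, and so we can replace the matching by a complex change of variables which starts at the turning points. Complex deformations are a classical tool for excluding resonances, see e.g.\ \cite{BCD}. The issue here is to keep the argument uniform while the turning points escape to infinity and the tail degenerates.

\subsection{The problem of strong cosmic censorship for $\Lambda>0$}

The Reissner--Nordstr\"om--de Sitter metric is
$$ g=-f\,dt^2+f^{-1}dr^2+r^2g_{\mathbb S^2},\qquad f(r)=1-\frac{2M}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}{3}, $$
where $f$ has three positive zeros $r_-<r_+<r_c$. They mark the Cauchy, event and cosmological horizons. The corresponding values of $\frac12|\partial_rf|$ are the surface gravities $\kappa_-$, $\kappa$ and $\kappa_c$. Beyond the Cauchy horizon the spacetime is not determined by initial data. Strong cosmic censorship asserts that generic perturbations make this horizon singular. The linear version of Christodoulou's formulation says that generic solutions of $\Box_g\Phi=m^2\Phi$ fail to be in $H^1_{\rm loc}$ there.

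The question goes back to Mellor and Moss \cite{MM}. It is decided by the ratio $\alpha/\kappa_-$, where $\alpha$ is the spectral gap of the exterior. Hintz and Vasy \cite{HV} showed that decay at rate $\alpha$ gives almost $\frac12+\alpha/\kappa_-$ derivatives in $L^2$ at the Cauchy horizon. Other results that are conditional on a decay rate are \cite{CF} and, for a nonlinear spherically symmetric model, \cite{CGNS}. Cardoso, Costa, Destounis, Hintz and Jansen \cite{CCDHJ} found numerically that $\alpha/\kappa_->\frac12$ close to extremality. Dias, Reall and Santos \cite{DRS} found even larger values for gravito--electromagnetic perturbations.

On the rigorous side, Joykutty \cite{Joy} constructed resonances of size $O(\kappa)$. The closest result to ours is due to Hintz \cite{Hintz}, who located \emph{all} Klein--Gordon resonances with $|\omega|=O(\kappa)$. These results bound $\alpha$ from above. A lower bound requires excluding resonances with $|\Im\omega|\lesssim\kappa\ll|\Re\omega|$ for all $\ell$ at once, and to our knowledge this has remained open. The high frequency theory \cite{SZ,Vasy,Dyatlov} applies to a fixed black hole and is not uniform in $\kappa$. Semiclassical estimates near the threshold energy, for Schwarzschild black holes, are the subject of \cite{Stucker}.

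\subsection{Notation and conventions}

We scale so that $r_+=1$ and write $r_-=1-\eps$. The pair $(\eps,r_c)$ determines $M$, $Q^2$ and $\Lambda$, smoothly up to $\eps=0$, through
\begin{equation}\label{eq:factor}
r^2f=\tfrac{\Lambda}{3}(r-r_-)(r-1)(r_c-r)(r+r_-+1+r_c).
\end{equation}
At $\eps=0$ one has
\begin{equation}\label{eq:A}
A:=\tfrac12\partial_r^2f(1)=\frac{(r_c-1)(r_c+3)}{r_c^2+2r_c+3}\in(0,1),\qquad M=\frac{2+A}{3},\qquad Q^2=\frac{1+A}{2}.
\end{equation}
For small $\eps$, both $\kappa$ and $\kappa_-$ equal $\frac12A\eps(1+O(\eps))$, whereas $\kappa_c\simeq1$.

We fix $r_c>1$ and $m\geq0$, and $\eps$ is always small. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ do not depend on $\eps$, $\ell$ or $\omega$ unless we say so. Everything is locally uniform in $r_c$: in each limit $\eps\to0$ below, $r_c$ may also vary and converge in $(1,\infty)$. A prime denotes $\frac{d}{dx}=f\frac{d}{dr}$, where $x$ is the tortoise coordinate. Finally,
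$$ \mu=\ell(\ell+1),\qquad \rho=r-1,\qquad \omega=\sigma-i\gamma,\qquad \nu=-\frac{i\omega}{\kappa},\qquad \nu_c=-\frac{i\omega}{\kappa_c}. $$

\subsection{The resonances}

The radial equations we consider have the form
\begin{equation}\label{eq:rad}
-w^{-2}(w^2\phi')'+fv\,\phi=\omega^2\phi,\qquad 1<r<r_c,
\end{equation}
with one of the following choices:
\begin{align*}
&(\mathrm S)& w&=r,& v&=\mu r^{-2}+m^2,& \ell&\geq0,\\
&(\mathrm G_\pm)& w&=1,& v&=\mu r^{-2}-q_\pm r^{-3}+4Q^2r^{-4},& \ell&\geq2.
\end{align*}
Here $q_\pm=3M\pm\sqrt{9M^2+4Q^2(\mu-2)}$. Case (S) is the Klein--Gordon equation. The cases $(\mathrm G_\pm)$ are the master equations for axial perturbations of the Einstein--Maxwell system \cite{Chandra,MM}. We call (S) with $\ell=m=0$ the \emph{exceptional mode}.

A solution of Eq.~\eqref{eq:rad} is \emph{outgoing} at $r=1$ if $\rho^{-\nu/2}\phi$ is smooth up to $r=1$. It is outgoing at $r_c$ if $(r_c-r)^{-\nu_c/2}\phi$ is smooth up to $r_c$. We call $\omega$ a \emph{resonance}, or quasinormal frequency, if some nontrivial solution is outgoing at both ends. Resonances are the zeros of an entire function $\cW_\ell$ defined in Section~\ref{sec:prelim}, and we count them with their order. The \emph{spectral gap} $\alpha$ is the infimum of $-\Im\omega$ over all $\ell$ and all resonances, leaving out the resonance $0$ of the exceptional mode. Set
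$$ \Delta_\ell:=\frac12+\sqrt{\frac14+\frac{v(1)|_{\eps=0}}{A}},\qquad \Delta_*:=\min_\ell\Delta_\ell . $$

\begin{theorem}\label{thm:main}
Consider one of the families $(\mathrm S)$, $(\mathrm G_+)$, $(\mathrm G_-)$. Let $B>0$ be different from all the numbers $\Delta_\ell+n$, $n\in\mathbb N_0$. If $\eps$ is sufficiently small, the following is a complete list of the resonances with $\Im\omega\geq-B\kappa$.
\begin{enumerate}
\item For each pair $(\ell,n)$ with $\Delta_\ell+n<B$ there is one simple, purely imaginary resonance of angular momentum $\ell$, and it satisfies
$$ \omega_{\ell,n}=-i\kappa\,[\Delta_\ell+n+o(1)]\qquad(\eps\to0). $$
\item The exceptional mode has in addition the simple resonance $\omega=0$.
\end{enumerate}
In particular, $\alpha/\kappa_-\to\Delta_*$ as $\eps\to0$.
\end{theorem}

We add a few comments.
\begin{itemize}
\item In case (S) one has $\Delta_*=\frac12+\sqrt{\frac14+m^2/A}\geq1$. The resonances in the list are those of \cite{Hintz}. What is new is that there are no others. We include a short derivation of the list, since we also need it for $(\mathrm G_\pm)$.
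\item For $(\mathrm G_\pm)$ one has $\Delta_*>2$, and $\Delta_*\to\infty$ as $r_c\to1$, as predicted in \cite{DRS}. The polar master equations have the same resonances in the half--plane under consideration. See Appendix~\ref{app:grav} for both facts.
\item For large $\ell$ we obtain an explicit resonance--free region which is much wider than a strip of width $O(\kappa)$, see Proposition~\ref{prop:contour}.
\end{itemize}

\subsection{Regularity at the Cauchy horizon}

Choose $r_i\in(r_-,1)$ and $r_o>r_c$. Let $t_*$ be a time function with spacelike level sets which, up to smooth functions of $r$, equals $t+x$ for $r<r_c$ and $t-x$ for $r>1$. We pose data on
$$ \Sigma=\{t_*=0,\ r_i\leq r\leq r_o\}. $$
Inside the black hole put $\tau=t-x$. In the coordinates $(\tau,r)$ the metric extends smoothly across the Cauchy horizon $\{r=r_-\}$. For $\tau_0$ large, the future domain of dependence of $\Sigma$ contains
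$$ \mathcal U=\{\tau\geq\tau_0,\ r_-<r\leq r_i\}. $$

\begin{theorem}\label{thm:scc}
Let $0<\beta<\frac12+\sqrt{\frac14+m^2/A}$ with $\beta\notin\mathbb N$, and let $\eps$ be sufficiently small. Suppose that $\Box_g\Phi=m^2\Phi$ with smooth data on $\Sigma$. Then there is a constant $\Phi_0$, equal to zero if $m>0$, such that
\begin{equation}\label{eq:reg}
|\partial_r^jZ(\Phi-\Phi_0)|\leq C\,e^{-\beta\kappa_-\tau}\big[1+(r-r_-)^{\beta-j}\big]\qquad\text{in }\mathcal U
\end{equation}
for every $j\in\mathbb N_0$ and every product $Z$ of $\partial_\tau$ and rotation fields. The constant $C$ depends on $\Phi$, $j$, $Z$, $\beta$ and the black hole. In particular, for small $\eps$ every such $\Phi$ extends across the Cauchy horizon as a function in $H^1_{\rm loc}$.
\end{theorem}

\begin{itemize}
\item The smallness of $\eps$ is locally uniform in $r_c$. So the linear version of Christodoulou's formulation fails, for smooth data, on an open set of black holes.
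\item By \eqref{eq:reg}, $\Phi$ is of class $C^\beta$ up to the horizon. If $m>0$ we can take $\beta>1$. Since $A\to0$ as $r_c\to1$, any prescribed finite regularity is then reached on suitable black holes.
\item Some smoothness of the data is necessary. Dafermos and Shlapentokh-Rothman \cite{DSR} proved that generic data of low regularity do produce $H^1$ blow--up.
\item Theorem~\ref{thm:scc} is a linear statement, and we do not claim that its exponent is optimal. We prove nothing about the nonlinear Einstein equations, and for $(\mathrm G_\pm)$ we do not reconstruct the metric perturbation.
\end{itemize}

\section{Preliminary transformations}\label{sec:prelim}

\subsection{The potentials}

By Eq.~\eqref{eq:factor} we have
$$ f=\rho(\rho+\eps)(r_c-r)h(r), $$
where $h$ is holomorphic and $|h|\simeq1$ in a fixed complex neighborhood of $[1,r_c]$. We put $x=0$ at $r=\frac12(1+r_c)$. For $x\leq0$,
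\begin{equation}\label{eq:x}
|x|\lesssim\int_\rho^\infty\frac{ds}{s(s+\eps)}=\frac1\eps\log\Big(1+\frac\eps\rho\Big)\leq\frac{1}{\sqrt{\rho(\rho+\eps)}},
\end{equation}
while $f\simeq e^{-2\kappa_cx}$ for $x\geq0$. Hence
\begin{equation}\label{eq:fdecay}
f\lesssim(1+x^2)^{-1}\qquad\text{on }\R .
\end{equation}

We use only three properties of $v$.
\begin{enumerate}
\item[(P1)] $v$ is a polynomial in $1/r$ whose coefficients are continuous up to $\eps=0$.
\item[(P2)] $v>0$ on $[1,r_c]$, also for $\eps=0$. The only exception is the exceptional mode, where $v\equiv0$.
\item[(P3)] $v/\mu\to r^{-2}$ as $\ell\to\infty$, uniformly in $\eps$ and locally uniformly in $r\in\C\setminus\{0\}$.
\end{enumerate}
They are evident, apart from (P2) for $(\mathrm G_\pm)$, which is checked in Appendix~\ref{app:grav}.

The function $u=w\phi$ solves Eq.~\eqref{eq:S} with
$$ V=f\,\big[v+w^{-1}\partial_r(f\partial_rw)\big]. $$
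Thus $|V|\lesssim(1+\mu)|f|$ in the above complex neighborhood. Solutions of Eq.~\eqref{eq:rad} satisfy
\begin{equation}\label{eq:energy}
(w^2\bar\phi\phi')'=w^2\big[|\phi'|^2+(fv-\omega^2)|\phi|^2\big].
\end{equation}

\begin{lemma}\label{lem:upper}
There are no resonances with $\Im\omega>0$.
\end{lemma}

\begin{proof}
A resonant solution would decay exponentially as $x\to\pm\infty$, together with its derivative. Integrating Eq.~\eqref{eq:energy} and using $v\geq0$ gives $\omega^2\in[0,\infty)$, a contradiction.
\end{proof}

\subsection{The Jost solutions}

Write $f=2\kappa\rho F$, so that $F=(1+\rho/\eps)(1+O(\rho))$ and $F=1$ at $\rho=0$. Then Eq.~\eqref{eq:rad} becomes
\begin{equation}\label{eq:frob}
(\rho\partial_\rho)^2\phi+\big[\rho\partial_\rho\log(w^2F)\big]\rho\partial_\rho\phi=\Big[\frac{\nu^2}{4F^2}+\frac{\rho v}{2\kappa F}\Big]\phi .
\end{equation}
The same formula holds at the cosmological horizon, with $r_c-r$, $\kappa_c$, $\nu_c$ in place of $\rho$, $\kappa$, $\nu$. There the function corresponding to $F$ is $1+O(r_c-r)$. Lemma~\ref{lem:frob} provides outgoing solutions
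$$ \phi_-=\rho^{\nu/2}\Big[\frac1{\Gamma(1+\nu)}+O(\rho)\Big],\qquad \phi_+=(r_c-r)^{\nu_c/2}\Big[\frac1{\Gamma(1+\nu_c)}+O(r_c-r)\Big] $$
which are entire in $\omega$. By the last part of that lemma, the resonances are exactly the zeros of
$$ \cW_\ell(\omega):=w^2(\phi_-\phi_+'-\phi_-'\phi_+). $$
Since $\cW_\ell(-\bar\omega)=\overline{\cW_\ell(\omega)}$, it suffices to consider $\sigma\geq0$.

\section{The normal forms for bounded $\nu$}

\subsection{Large $\ell$ and Bessel's equation}

Near the event horizon the Liouville--Green variable $\int_{-\infty}^x\sqrt V$ equals $2\sqrt s$ to leading order, where $s=\mu\rho/(2\kappa)$. As in \cite{CDST}, this variable removes the large parameter from the tail. The limiting solution $I_\nu(2\sqrt s)$ grows into the barrier for \emph{every} complex order $\nu$, and this leaves no room for a resonance.

\begin{proposition}\label{prop:bessel}
For every $R>0$ there are $\ell_0$ and $\eps_0$ such that no resonance satisfies $|\omega|\leq R\kappa$ when $\ell\geq\ell_0$ and $\eps\leq\eps_0$.
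\end{proposition}

\begin{proof}
Otherwise there is a sequence of resonances with $\ell\to\infty$, $\eps\to0$ and $\nu\to\nu_0$. Along it $\nu_c\to0$. Substitute $\rho=2\kappa s/\mu$ in Eq.~\eqref{eq:frob}. For bounded $s\in\C$ we have $\rho/\eps\to0$. So by (P3) the coefficients converge, locally uniformly in $s$, to those of
$$ (s\partial_s)^2\phi=\big(\tfrac14\nu_0^2+s\big)\phi . $$
By Lemma~\ref{lem:frob}, a nonzero multiple of $\phi_-$ converges locally uniformly on $s>0$, with derivatives, to
$$ \sum_{n\geq0}\frac{s^{n+\nu_0/2}}{n!\,\Gamma(n+1+\nu_0)}=I_{\nu_0}(2\sqrt s). $$
In the same way, in the variable $s=\mu(r_c-r)/(2\kappa_cr_c^2)$ a nonzero multiple of $\phi_+$ converges to $I_0(2\sqrt s)$. In particular $\phi_\pm\not\equiv0$ far out in the sequence, and the resonant solution $\phi$ is a multiple of each of them.

For fixed complex order, $\partial_z\log I_\nu(z)\to1$ as $z\to+\infty$ \cite{Olver}. Fix $s_0$ large, and let $a<b$ be the values of $x$ which correspond to $s=s_0$ at the two horizons. Far out in the sequence we then have
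$$ \Re(\bar\phi\phi')(a)>0>\Re(\bar\phi\phi')(b). $$
On the other hand, $\mu f(a)\simeq\kappa^2s_0$, $\mu f(b)\simeq s_0$, and $f\gtrsim\min\{f(a),f(b)\}$ on $[a,b]$. Hence $fv\gtrsim\kappa^2s_0$ on $[a,b]$, and so $fv\geq|\omega|^2$ there if $s_0$ was chosen large enough. By Eq.~\eqref{eq:energy}, $w^2\Re(\bar\phi\phi')$ is then nondecreasing on $[a,b]$. This is a contradiction.
\end{proof}

\subsection{Fixed $\ell$ and Legendre's equation}

For the scalar field the zeros described next were found in \cite{Hintz} by a different method.

\begin{proposition}\label{prop:legendre}
Fix $\ell$ and $R>0$. For small $\eps$ there are holomorphic zero--free functions $N_\eps$ on $\{|\nu|<R\}$ such that
$$ N_\eps(\nu)\,\cW_\ell(i\kappa\nu)\longrightarrow\frac1{\Gamma(\Delta_\ell+\nu)}\qquad(\eps\to0) $$
locally uniformly. For the exceptional mode the limit is $1/\Gamma(\nu)$ instead.
\end{proposition}

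\begin{proof}
Write $\Delta=\Delta_\ell$ and substitute $\rho=\eps\zeta$. Then $F\to1+\zeta$ and $\eps v/(2\kappa)\to\Delta(\Delta-1)$. So Eq.~\eqref{eq:frob} tends to
\begin{equation}\label{eq:leg}
\partial_\zeta\big(\zeta(1+\zeta)\partial_\zeta\phi\big)=\Big[\frac{\nu^2}{4\zeta(1+\zeta)}+\Delta(\Delta-1)\Big]\phi .
\end{equation}
We apply Lemma~\ref{lem:frob} near $\zeta=0$, and continuous dependence on the coefficients elsewhere. This shows that $\eps^{-\nu/2}\phi_-$ converges, locally uniformly in $\zeta>0$ and $\nu$, to the Legendre function $P(\zeta)=P^{-\nu}_{\Delta-1}(1+2\zeta)$. It remains to follow $\phi_+$ into the region $\rho\simeq\eps$.

Assume first that $v>0$, so that $\Delta>1$. Let $Y(\zeta,\nu)$ be the solution of Eq.~\eqref{eq:leg} with $Y\sim\zeta^{-\Delta}$ as $\zeta\to\infty$. It is entire in $\nu$. The classical asymptotics
$$ \zeta^{1-\Delta}P(\zeta)\to\frac{\Gamma(2\Delta-1)}{\Gamma(\Delta)\Gamma(\Delta+\nu)}\qquad(\zeta\to\infty), $$
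see \cite{Olver}, give
\begin{equation}\label{eq:WPY}
\zeta(1+\zeta)(P\,\partial_\zeta Y-Y\partial_\zeta P)=-\frac{\Gamma(2\Delta)}{\Gamma(\Delta)\Gamma(\Delta+\nu)} .
\end{equation}

On compact subsets of $(1,r_c)$, $\phi_+$ converges to the solution $\phi_0$ of
$$ \partial_r(w^2f\partial_r\phi_0)=w^2v\phi_0\qquad(\eps=0) $$
that is regular at $r_c$ with $\phi_0(r_c)=1$. Since $v>0$, this solution is decreasing in $r$, and so $\phi_0\geq1$. For this equation $r=1$ is a regular singular point with exponents $\Delta-1>0$ and $-\Delta$. As $\phi_0$ does not tend to zero, $\rho\partial_\rho\phi_0/\phi_0\to-\Delta$ as $\rho\to0$.

Put $p=\Delta+\rho\partial_\rho\phi_+/\phi_+$. As long as $|p|\leq1$ and $\eps\leq\rho\leq\frac12(r_c-1)$, Eq.~\eqref{eq:frob} yields
$$ \rho\partial_\rho p=(2\Delta-1)p-p^2+O(\rho+\eps/\rho)+o(1), $$
with constants depending on $\ell$ and $R$. Given $\delta\in(0,\frac12]$, we can therefore choose $K=K(\delta)$ so large that the following two statements hold for small $\eps$:
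\begin{itemize}
\item $|p|<\delta$ at $\rho=1/K$;
\item $\rho\partial_\rho|p|>0$ whenever $|p|=\delta$ and $K\eps\leq\rho\leq1/K$.
\end{itemize}
Moving in the direction of decreasing $\rho$, we conclude that $\phi_+\neq0$ and $|p|\leq\delta$ on $K\eps\leq\rho\leq1/K$.

Let $K_0=K(\frac12)$, and normalize $\phi_+$ by its value at $\zeta=K_0$. The normalized functions have bounded Cauchy data at $K_0$. Any limit along a sequence with $\eps\to0$ and convergent $\nu$ solves Eq.~\eqref{eq:leg} and satisfies $\zeta\partial_\zeta\log\phi\to-\Delta$ as $\zeta\to\infty$. It is therefore a multiple of $Y$. Thus $Y(K_0,\nu)\neq0$, and the normalized $\phi_+$ converges to $Y/Y(K_0,\nu)$, locally uniformly in $\nu$. The claim now follows from Eq.~\eqref{eq:WPY}.

Now let $v\equiv0$. Then
$$ P=\frac{e^{\nu X}}{\Gamma(1+\nu)},\qquad X=\tfrac12\log\frac\zeta{1+\zeta}=\lim_{\eps\to0}\kappa x . $$
At $\omega=0$ we have $\phi_+\equiv1$. The function $\dot\phi=\partial_\omega\phi_+|_{\omega=0}$ satisfies $(r^2\dot\phi')'=0$, and it differs from $ix$ by a function of $r$ that is smooth at $r_c$. Hence $r^2\dot\phi'=ir_c^2$. At $x=0$ this gives
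$$ \phi_+\to1,\qquad \psi:=\kappa^{-1}r^2\phi_+'\to-\nu r_c^2 . $$
In the variable $X=\kappa x$ the equation is the system $\partial_X\phi_+=r^{-2}\psi$, $\partial_X\psi=\nu^2r^2\phi_+$. Its coefficients are bounded, and $r\to1$ for each $X<0$. It follows that $\phi_+\to\cosh(\nu X)-r_c^2\sinh(\nu X)$ for $X<0$, together with the first derivative. Therefore
$$ \kappa^{-1}\eps^{-\nu/2}\cW_0\to-\frac{\nu(1+r_c^2)}{\Gamma(1+\nu)}=-\frac{1+r_c^2}{\Gamma(\nu)} .\qedhere $$
\end{proof}

\section{Absence of resonances for large $\nu$}

In this section $\sigma>0$ and $\gamma\geq0$, and we work with Eq.~\eqref{eq:S}. We put $u_\pm=w\phi_\pm$. Since $\nu$ and $\nu_c$ are not real, these solutions are nontrivial, and a resonant solution is a multiple of both.

\subsection{The outgoing condition at a finite distance}

When $\gamma>\kappa$, the Volterra integral for $u_-$ diverges at $x=-\infty$. We use analyticity at the horizon instead.

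\begin{lemma}\label{lem:ric}
There is a $c_0>0$ with the following property. At every $r\in\C$ with $0<|r-1|\leq c_0\eps$ and $(1+\mu)|f(r)|\leq c_0\sigma^2$ we have
$$ \Big|\frac{u_-'}{u_-}+i\omega\Big|\lesssim\frac{(1+\mu)|f(r)|}{\sigma}. $$
The same bound holds for $u_+'/u_+-i\omega$ if $0<|r-r_c|\leq c_0$ and $(1+\mu)|f(r)|\leq c_0\sigma^2$.
\end{lemma}

\begin{proof}
The function
$$ \xi=\rho\exp\int_0^\rho\Big(\frac1{F(s)}-1\Big)\frac{ds}s=\rho\,[1+O(\rho/\eps)] $$
is a holomorphic coordinate on a disc of radius $\simeq\eps$, and $\xi'=2\kappa\xi$. On this disc $|V|\lesssim(1+\mu)\kappa|\xi|$. Let $d$ be the value of $|\xi|$ at the given point. Consider the Banach algebra of series $y=\sum_{n\geq1}y_n\xi^n$ with norm $\|y\|=\sum|y_n|d^n$. For $c_0$ small, Cauchy's estimates give
$$ \|V\|\lesssim(1+\mu)\kappa d\simeq(1+\mu)|f(r)|, $$
and hence $\|V\|\leq\frac12\sigma^2$.

The ansatz $u'/u=-i\omega+y$ leads to
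$$ Ly=V-y^2,\qquad L=2\kappa\xi\partial_\xi-2i\omega . $$
The operator $L$ multiplies $\xi^n$ by $2\kappa n-2\gamma-2i\sigma$, so that $\|L^{-1}\|\leq1/(2\sigma)$. Thus $y\mapsto L^{-1}(V-y^2)$ is a contraction of the ball of radius $\|V\|/\sigma$. Its fixed point yields the solution
$$ u=\xi^{\nu/2}\exp\sum_{n\geq1}\frac{y_n\xi^n}{2\kappa n}. $$
This solution is outgoing, and hence a multiple of $u_-$. The proof at $r_c$ is the same, on a disc of radius $\simeq1$.
\end{proof}

\subsection{Large $\ell$}

The potential varies on the length scale $1/k$, where
$$ k=k(x):=\rho+\eps . $$
The next lemma makes this precise. It covers at once the exponential tails, the inverse square region $\eps\ll\rho\ll1$, and the top of the barrier.

\begin{lemma}\label{lem:barrier}
Let $\ell$ be large and $\eps$ small.
\begin{enumerate}
\item We have $V\simeq\mu f$ on $\R$. The function $V$ has a single critical point $x_0=O(1)$, which is a maximum, and
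$$ |V'|\simeq k\,V\min\{1,|x-x_0|\}. $$
\item There is a $c_1>0$ such that $r$, $V$ and all solutions of Eq.~\eqref{eq:S} extend holomorphically to the union of the discs $|z-x|<c_1/k(x)$, $x\in\R$. On each of these discs,
$$ |r(z)-r(x)|\leq\tfrac12\operatorname{dist}(r(x),\{1,r_c\}),\qquad |f(r(z))|\lesssim f(r(x)),\qquad |V''(z)|\lesssim k(x)^2V(x). $$
\end{enumerate}
\end{lemma}

\begin{proof}
One computes
$$ \partial_r(f/r^2)=-2r^{-5}(r^2-3Mr+2Q^2)=2r^{-5}(r-r_1)(r_2-r). $$
By Rolle's theorem $r_1\in[r_-,1]$ and $r_2\in(1,r_c)$, also for $\eps=0$. So $r_2$ stays away from $1$ and $r_c$. Evaluation at $r=1$ gives $(1-r_1)(r_2-1)=\kappa$. Thus $r-r_1\simeq k$ on $[1,r_c]$.

Put $d=\rho(r_c-r)$, so that $f\simeq kd$. By (P3), $V\simeq\mu f$ and
$$ \partial_r\log V=\frac{2(r-r_1)(r_2-r)}{r^3f}+o(1)\qquad(\ell\to\infty), $$
with an error that is small in $C^1[1,r_c]$. The main term is comparable to $(r_2-r)/d$ and has a simple zero at $r_2$. Hence $\partial_r\log V$ has a single zero $r_0$, close to $r_2$, and it is comparable to $(r_0-r)/d$. Multiplication by $f$ proves (1), because $|r-r_0|\simeq\min\{1,|x-x_0|\}$.

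For (2), note that $|f|\simeq kd$ on the complex disc $|r-r(x)|\leq cd$ if $c$ is small. So the solution of $dr/dz=f(r)$ exists and stays in this disc for $|z-x|\leq 2c_1/k$, with some small $c_1$. There $|V|\lesssim V(x)$, and Cauchy's estimate bounds $V''$ on the disc of half the radius. The extensions to different discs are compatible, since they agree on the real axis.
\end{proof}

\begin{proposition}\label{prop:contour}
There are $c,\eps_0>0$ and $\ell_0$ such that, for $\ell\geq\ell_0$ and $\eps\leq\eps_0$, no resonance satisfies $\sigma>0$ and
$$ 0\leq\gamma\leq\gamma_0:=c\min\{1,\ \sigma,\ (\kappa^2\sigma)^{1/3}\}. $$
\end{proposition}

\begin{proof}
Let $u$ be a resonant solution. We will choose three small constants $\delta$, $\theta$, $c$, in this order.

\smallskip
\emph{Step 1: The contour.}
If $\sigma^2<V(x_0)$, let $x_-<x_0<x_+$ be the turning points, where $V=\sigma^2$. Otherwise put $x_-=x_+=x_0$. Define $a<x_-$ and $b>x_+$ by
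$$ \rho(a)=\delta\min\{\eps,\rho(x_-)\},\qquad r_c-r(b)=\delta\,(r_c-r(x_+)). $$
Since $V(x_\pm)\leq\sigma^2$, we have
\begin{equation}\label{eq:ends}
\mu f\lesssim\delta\sigma^2\qquad\text{at $a$ and at $b$}.
\end{equation}
Let $s=x-x_-$ on $[a,x_-]$, $s=0$ on $[x_-,x_+]$, and $s=x-x_+$ on $[x_+,b]$. We claim that
\begin{equation}\label{eq:sk}
|s|k\leq C_\delta\qquad\text{on }[a,b].
\end{equation}
On $[x_+,b]$ this holds because $k\simeq1$ and $b-x_+\lesssim\log(1/\delta)$. On $[a,x_-]$, with $\rho_-=\rho(x_-)$, we have
$$ |s|\simeq\int_\rho^{\rho_-}\frac{dy}{y(y+\eps)}=\frac1\eps\log\frac{\rho_-(\rho+\eps)}{\rho(\rho_-+\eps)} . $$
The last expression is at most $1/\rho$ if $\rho\geq\eps$, and at most $\eps^{-1}\log(2/\delta)$ if $\rho<\eps$. This proves \eqref{eq:sk}.

For $\theta$ small in terms of $\delta$, the curve
$$ z(x)=x+i\theta s,\qquad a\leq x\leq b, $$
therefore lies in the domain of Lemma~\ref{lem:barrier}. By \eqref{eq:ends} and Lemma~\ref{lem:ric},
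\begin{equation}\label{eq:bc}
\frac{u_z}{u}=-i\sigma[1+O(\delta+c)]\ \text{ at }z(a),\qquad \frac{u_z}{u}=i\sigma[1+O(\delta+c)]\ \text{ at }z(b).
\end{equation}
We fix $\delta$ so small that these errors are at most $\frac14$ for all small $c$. From now on constants may depend on $\delta$.

\smallskip
\emph{Step 2: The potential on the contour.}
Let $x$ lie in one of the two outer intervals. Between $x$ and $x_\pm$ we have $V\geq V(x)$ and $k\gtrsim k(x)$. Lemma~\ref{lem:barrier}(1), the bound $k\lesssim1$ and \eqref{eq:sk} give
$$ \sigma^2-V(x)\geq V(x_\pm)-V(x)\gtrsim V(x)\,k|s|\min\{1,|s|\}\gtrsim V(x)\,k^2s^2 . $$
Moreover $sV'(x)\leq0$. By Taylor's formula and Lemma~\ref{lem:barrier}(2),
\begin{equation}\label{eq:Vz}
\sigma^2-V(z(x))=[1+O(\theta^2)]\,(\sigma^2-V(x))+i\theta|sV'(x)|,
\end{equation}
where the $O$--term may be complex.

\smallskip
\emph{Step 3: An energy estimate.}
Put $U(x)=u(z(x))$ and $\dot z=dz/dx$. Then
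$$ \frac d{dx}(\bar Uu_z)=\bar{\dot z}\,|u_z|^2+\dot z\,(V(z)-\omega^2)|U|^2 . $$
We multiply by $\lambda=\frac\theta2+i$ and take real parts.

On $[x_-,x_+]$ we have $\dot z=1$ and $V\geq\sigma^2$, unless this interval is a point. There
$$ \Re(\lambda\bar{\dot z})=\tfrac\theta2,\qquad \Re[\lambda\dot z(V-\sigma^2)]=\tfrac\theta2|V-\sigma^2| . $$
On the outer intervals $\dot z=1+i\theta$. Hence $\Re(\lambda\bar{\dot z})=\frac{3\theta}2$ and $\lambda\dot z=-\frac\theta2+i(1+\frac{\theta^2}2)$. For small $\theta$, which we now fix, Eq.~\eqref{eq:Vz} gives
$$ \Re\big[\lambda\dot z\,(V(z)-\sigma^2)\big]\geq\tfrac\theta4|V(x)-\sigma^2| . $$
By \eqref{eq:bc}, the boundary terms satisfy
$$ \Re\big[\lambda\bar Uu_z\big]_a^b\leq-\tfrac\sigma2\big(|U(a)|^2+|U(b)|^2\big). $$
Finally, $|\omega^2-\sigma^2|\leq3\gamma_0\sigma$. Altogether, with norms in $L^2(a,b)$,
\begin{equation}\label{eq:key}
\sigma|U(a)|^2+\|U'\|^2+\int_a^b|V(x)-\sigma^2|\,|U|^2dx\leq C_1\gamma_0\sigma\|U\|^2 ,
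\end{equation}
where $C_1$ does not depend on $c$.

\smallskip
\emph{Step 4: The uncertainty principle.}
Let $\mathcal S$ be the set of $x\in[a,b]$ with $|V(x)-\sigma^2|\leq2C_1\gamma_0\sigma$. By \eqref{eq:key}, at least half of $\|U\|^2$ comes from $\mathcal S$. By \eqref{eq:key} and $\gamma_0\leq\sigma$, we also have
$$ \sup|U|^2\leq|U(a)|^2+2\|U\|\|U'\|\lesssim(\gamma_0\sigma)^{1/2}\|U\|^2 . $$
Since $U\not\equiv0$, it follows that $|\mathcal S|(\gamma_0\sigma)^{1/2}\gtrsim1$.

For small $c$ we have $V\geq\frac12\sigma^2$ on $\mathcal S$. By Lemma~\ref{lem:barrier}(1), at points of $\mathcal S$ we thus have $|V'|\gtrsim\kappa\sigma^2$ if $|x-x_0|\geq1$, and $|V'|\gtrsim\sigma^2|x-x_0|$ otherwise. As $V$ is monotone on either side of $x_0$, this gives
$$ |\mathcal S|\lesssim\frac{\gamma_0}{\kappa\sigma}+\Big(\frac{\gamma_0}{\sigma}\Big)^{1/2}. $$
Consequently,
$$ 1\lesssim\frac{\gamma_0^{3/2}}{\kappa\sigma^{1/2}}+\gamma_0\leq c^{3/2}+c , $$
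which is false for small $c$.
\end{proof}

\subsection{Fixed $\ell$}

For small $\ell$ the potential need not be a single barrier, and there may be a resonance at zero. We argue with the flux instead.

\begin{proposition}\label{prop:flux}
Fix $\ell$ and $B>0$. There are $R,\eps_0>0$ such that, for $\eps\leq\eps_0$, no resonance satisfies $\sigma\geq R\kappa$ and $0\leq\gamma\leq B\kappa$.
\end{proposition}

\begin{proof}
Constants may depend on $\ell$ and $B$. Let $u=w\phi$ be a resonant solution. By \eqref{eq:fdecay} we have $|V|\lesssim(1+x^2)^{-1}$. By \eqref{eq:x} we can choose $X\simeq1/\kappa$ such that Lemma~\ref{lem:ric} applies at $x=\pm X$ when $R$ is large. It gives
$$ u'/u=\pm i\omega+O(\kappa^2/\sigma)\qquad\text{at }x=\pm X. $$

Let $K$ be large, and then take $R$ so large that $b:=K/\sigma<X$. The functions $y_\pm=u'\pm i\omega u$ satisfy
$$ y_\pm'=\pm i\omega y_\pm+\frac{V}{2i\omega}(y_+-y_-). $$
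On $[-X,-b]$ we have $|e^{\pm i\omega x}|\simeq1$, because $\gamma X\lesssim1$. We also have
$$ \int_{-X}^{-b}\frac{|V|}{|\omega|}\,dx\lesssim\frac1K,\qquad |y_+(-X)|\lesssim R^{-2}|y_-(-X)| . $$
Gronwall's inequality yields $|y_+(-b)|\lesssim(K^{-1}+R^{-2})|y_-(-b)|$. The same argument applies on $[b,X]$, with $y_+$ and $y_-$ interchanged. Hence, for $K$ large, which we now fix, and $R$ large,
\begin{equation}\label{eq:bc2}
|u'\mp i\sigma u|\leq\tfrac12\sigma|u|\qquad\text{at }x=\pm b .
\end{equation}

Put $N=|u(-b)|+|u(b)|>0$. We claim that $|u|\lesssim N$ on $[-b,b]$. Let $\delta>0$ be small. For $\delta/\sigma\leq|x|\leq b$ we have $|V-\omega^2|\leq C_\delta\sigma^2$. So \eqref{eq:bc2} and Gronwall's inequality give
$$ |u|+|u'|/\sigma\leq C_\delta N $$
on this set. The same bound holds for $\phi$, since $|w'|\leq f\leq C_\delta\sigma$ there. On $I=[-\delta/\sigma,\delta/\sigma]$ we integrate the real part of Eq.~\eqref{eq:energy}. As $v\geq0$ and $\Re\omega^2\leq\sigma^2$, we get
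$$ \int_I|\phi'|^2\leq C_\delta\sigma N^2+C\delta\sigma\sup_I|\phi|^2 . $$
Therefore
$$ \sup_I|\phi|^2\leq C_\delta N^2+\frac{4\delta}\sigma\int_I|\phi'|^2\leq C_\delta N^2+C\delta^2\sup_I|\phi|^2 , $$
where $C$ does not depend on $\delta$. Choosing $\delta$ small proves the claim.

Finally, $(\Im\bar uu')'=2\sigma\gamma|u|^2$. Together with \eqref{eq:bc2} this implies
$$ \sigma N^2\lesssim\big[\Im\bar uu'\big]_{-b}^{b}=2\sigma\gamma\int_{-b}^b|u|^2\lesssim\gamma N^2 . $$
Thus $\sigma\lesssim\kappa$, with a constant independent of $R$. This is impossible for large $R$.
\end{proof}

\section{The spectral gap and the Cauchy horizon}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:upper} and symmetry, we only need to consider $\sigma\geq0$ and $0\leq\gamma\leq B\kappa$. Let $c$ be the constant of Proposition~\ref{prop:contour}, and put $R_0=\max\{1,(B/c)^3\}$. If $\sigma\geq R_0\kappa$ and $\eps$ is small, then $\gamma_0\geq B\kappa$. So for large $\ell$ there are no resonances with $\sigma\geq R_0\kappa$. Proposition~\ref{prop:bessel}, with $R=R_0+B$, excludes the remaining ones.

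Hence there is an $\ell_0$ such that, for small $\eps$, the modes $\ell\geq\ell_0$ have no resonances with $\Im\omega\geq-B\kappa$. We may assume that $\Delta_\ell>B$ for these modes.

For the finitely many $\ell<\ell_0$, Proposition~\ref{prop:flux} confines all resonances in this half--plane to a fixed disc in the variable $\nu$. We now apply Proposition~\ref{prop:legendre} and Hurwitz's theorem. The zeros of $1/\Gamma(\Delta_\ell+\nu)$ are simple and lie at $\nu=-\Delta_\ell-n$. This gives the resonances in (1). They are purely imaginary because each is locally unique and the zero set is symmetric under $\omega\mapsto-\bar\omega$.

In the exceptional mode $\Delta_0=1$, and $1/\Gamma(\nu)$ has one more simple zero, at $\nu=0$. The corresponding resonance is exactly $0$, since constants solve the equation.

The last assertion follows by taking $B>\Delta_*$ and recalling that $\kappa_-/\kappa\to1$. \qed

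\subsection{Proof of Theorem \ref{thm:scc}}

We use the standard resonance expansion on a fixed black hole. It follows from \cite{Vasy} and \cite{Dyatlov}, and it is worked out for the present metrics in \cite[Section 2]{HV}. Let
$$ \lambda_{\rm ph}=\big[f(r_2)(r_2-r_1)r_2^{-3}\big]^{1/2} $$
be the Lyapunov exponent of the photon sphere $r=r_2$, with $r_1$, $r_2$ as in the proof of Lemma~\ref{lem:barrier}. The statement we need is the following.

\smallskip
\emph{Suppose that $0<\alpha'<\frac12\lambda_{\rm ph}$, and that there is no resonance with $\Im\omega\geq-\alpha'$, apart from $\omega=0$ when $m=0$. Then every solution with smooth data on $\Sigma$ satisfies $\Phi-\Phi_0=O(e^{-\alpha't_*})$ on $\{t_*\geq0,\ r_i\leq r\leq r_o\}$, together with all its derivatives. Here $\Phi_0$ is a constant, which vanishes if $m>0$.}
\smallskip

Choose $\beta<\beta'<\Delta_*$ and put $\alpha'=\beta'\kappa_-$. Since $\lambda_{\rm ph}\simeq1$ as $\eps\to0$, Theorem~\ref{thm:main} shows that the hypotheses hold for small $\eps$. We fix such an $\eps$ and allow all constants to depend on it. It remains to propagate the decay from $r=r_i$ to the Cauchy horizon. This step is known in terms of Sobolev spaces \cite{HV}. We give a direct proof of the pointwise form \eqref{eq:reg}.

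The surface $r=r_i$ is spacelike. We multiply the Cauchy data of $\Phi-\Phi_0$ on it by a smooth cutoff in $t$, which vanishes for early times and equals $1$ for late times. By finite speed of propagation, this does not change the solution in $\mathcal U$ if $\tau_0$ is large. We expand in spherical harmonics and take the Fourier transform in $t$ along the line $\Im\omega=-\beta\kappa_-$. Each coefficient $\phi(r)$ solves Eq.~\eqref{eq:rad} on $(r_-,r_i]$.

Write $O_*(\cdot)$ for a bound whose constant decays faster than any power of $1+|\omega|+\ell$. Since $\beta<\beta'$, the Cauchy data of $\phi$ at $r_i$ are $O_*(1)$.

In the interior $f<0$, and $\varrho:=r-r_-\simeq e^{-2\kappa_-x}$ with $x\to+\infty$ at the Cauchy horizon. For $u=r\phi$ consider
$$ \mathcal E=|u'|^2+\big(1+\sigma^2+\mu|f|r^{-2}\big)|u|^2 . $$
We have $V=-\mu|f|r^{-2}+O(1)$, $|(fr^{-2})'|\lesssim|f|$ and $|\omega^2-\sigma^2|\lesssim1+|\sigma|$. Hence $|\mathcal E'|\leq C\mathcal E$, with $C$ independent of $\sigma$ and $\ell$.

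Define $\varphi=e^{-i\omega x}\phi$, so that $e^{-i\omega t}\phi=e^{-i\omega\tau}\varphi$. By the bound on $\mathcal E$ and the equation, every $\varphi^{(j)}=\partial_r^j\varphi$ is $O_*(\varrho^{-n})$ for some $n=n(j)$. The equation for $\varphi$ reads
$$ \partial_r(f\partial_r\varphi)+2i\omega\,\partial_r\varphi+\tfrac2r\,(f\partial_r\varphi+i\omega\varphi)=v\varphi . $$
We divide by $f/\varrho=-2\kappa_-+O(\varrho)$ and differentiate $j-1$ times. The result is
\begin{equation}\label{eq:boot}
\Big(\varrho\partial_r+j-\frac{i\omega}{\kappa_-}\Big)\varphi^{(j)}=\varrho\,a_j\varphi^{(j)}+\sum_{l<j}a_{jl}\varphi^{(l)},\qquad j\geq1,
\end{equation}
with coefficients that are bounded on $[r_-,r_i]$ by a power of $1+|\omega|+\ell$. Note that $\Re(i\omega/\kappa_-)=\beta$. If the right--hand side of Eq.~\eqref{eq:boot} is $O_*(\varrho^p)$ with $p\neq\beta-j$, then integration from $r_i$ gives $\varphi^{(j)}=O_*(\varrho^{\beta-j}+\varrho^p)$.

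We claim that
\begin{equation}\label{eq:phij}
\varphi^{(j)}=O_*(1+\varrho^{\beta-j}),\qquad j\geq0 .
\end{equation}
Let $j\geq1$, and suppose that $\varphi^{(j)}=O_*(1+\varrho^{\beta-j}+\varrho^{-n})$, where neither $n$ nor $n+\beta$ is an integer. This is true for some large $n$. Then the right--hand side of Eq.~\eqref{eq:boot} is
$$ O_*(1+\varrho^{\beta-j+1}+\varrho^{1-n}). $$
For $j=1$ this follows by integrating $\varphi^{(1)}$ to bound $\varphi$, and for $j\geq2$ it follows from \eqref{eq:phij} for lower derivatives. None of the three exponents equals $\beta-j$. So we may replace $n$ by $n-1$, and finitely many repetitions prove \eqref{eq:phij} for this $j$. The case $j=0$ follows from $j=1$ by integration.

Summing over the spherical harmonics and integrating over $\sigma$, with $|e^{-i\omega\tau}|=e^{-\beta\kappa_-\tau}$, we obtain \eqref{eq:reg}. Since $\Delta_*\geq1$, we may choose $\beta\in(\frac12,1)$. Then all first derivatives of $\Phi$ are locally square integrable up to $r=r_-$, and $\Phi$ has an $H^1_{\rm loc}$ extension. \qed

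\appendix

\section{Frobenius solutions}

The following standard facts, cf.\ \cite{Olver}, are recorded because the resonances in Theorem~\ref{thm:main} can lie at or near negative integer values of $\nu$.

\begin{lemma}\label{lem:frob}
Let $\mathfrak a$, $\mathfrak b$ be holomorphic in $|\zeta|<R$ and vanish at $0$, and let $\nu\in\C$. The equation
$$ (\zeta\partial_\zeta)^2y+\mathfrak a\,\zeta\partial_\zeta y=(\tfrac14\nu^2+\mathfrak b)\,y $$
has a solution $y=\zeta^{\nu/2}\sum_{n\geq0}y_n\zeta^n$ with $y_0=1/\Gamma(1+\nu)$ and the following properties.
\begin{enumerate}
\item The series depends continuously on $(\mathfrak a,\mathfrak b,\nu)$ with respect to locally uniform convergence in the disc. It depends holomorphically on a parameter if these data do.
\item If $y\not\equiv0$, every solution for which $\zeta^{-\nu/2}$ times the solution is smooth up to $0$ is a multiple of $y$. If $y\equiv0$, every solution has this smoothness property.
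\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients are determined by
$$ n(n+\nu)y_n=\sum_{j<n}\big[\mathfrak b_{n-j}-(j+\tfrac\nu2)\mathfrak a_{n-j}\big]y_j . $$
By induction $y_n=P_n/\Gamma(n+1+\nu)$, where $P_n$ is a polynomial in $\nu$ and the Taylor coefficients of $\mathfrak a$ and $\mathfrak b$. We use this formula for all $\nu$. If $R'<R$, Cauchy's estimates give
$$ |y_n|R'^{\,n}\leq\frac Cn\max_{j<n}|y_j|R'^{\,j} $$
for large $n$, locally uniformly in the data. This proves convergence and (1).

The Taylor coefficients of any smooth factor obey the same recursion. They determine the solution, since no nontrivial solution vanishes to infinite order at a regular singular point. This settles (2) unless $\nu=-N$ with $N\in\mathbb N$. In that case $y_0=\dots=y_{N-1}=0$, and $y_N$ is a nonzero multiple of the right--hand side of the $N$th equation, computed from the leading coefficient $1$. If this number is nonzero, the leading coefficient of every smooth factor must vanish, and $y$ spans all such solutions. If it is zero, then $y\equiv0$, and the coefficients of order $0$ and $N$ can both be chosen freely.
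\end{proof}

\section{The gravito--electromagnetic potentials}\label{app:grav}

By \eqref{eq:A} we have $M<|Q|<1$ for small $\eps$. Hence $q_+\leq(2\ell+4)|Q|$. The discriminant of $\mu r^2-q_+r+4Q^2$ is thus at most $4Q^2(4-3\ell^2)$, which is negative for $\ell\geq2$. Since $q_-<q_+$, this proves (P2) for both signs.

At $\eps=0$, Eq.~\eqref{eq:A} gives
$$ v(1)=\mu+A\mp\sqrt{A^2+2(1+A)\mu}\qquad\text{for }(\mathrm G_\pm). $$
The smallest value occurs for $(\mathrm G_+)$ with $\ell=2$. It equals $6+A-\sqrt{A^2+12A+12}$, which exceeds $2A$ for $A<1$ and tends to $6-\sqrt{12}$ as $A\to0$. Therefore $\Delta_*>2$, and $\Delta_*\to\infty$ as $r_c\to1$.

The polar equations are related to the axial ones by Chandrasekhar's transformation \cite{Chandra,MM}. For $q=q_\pm$ put
$$ W=W_0+\frac{qf}{r\,[(\mu-2)r+q]},\qquad W_0=\frac{\mu(\mu-2)}{2q}. $$
The denominator is positive for $r\geq1$, because $\mu-2+6M>4Q^2$. The axial potential is $fv=W^2-W'-W_0^2$, and the polar one is $W^2+W'-W_0^2$.

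The operators $W\pm\frac d{dx}$ map solutions of either equation to solutions of the other, and they preserve the outgoing conditions. On solutions, their composition is multiplication by $\omega^2+W_0^2$. So the two equations have the same resonances, except possibly for $\omega=\pm i|W_0|$. Since $|W_0|\gtrsim1$, the lower of these points is outside the half--plane $\Im\omega\geq-B\kappa$ for small $\eps$. A polar resonance at the upper point would be an $L^2$ solution of $u'=Wu$. There is none, because $W\to W_0$ at both ends.

\end{document}
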